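\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{exs}[prop]{Examples}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\K}{\mathcal K}
\DeclareMathOperator{\codim}{codim}

\begin{document}

\begin{center}{\Large\bf GENERIC SINGULARITIES\\[1mm]
IN ARBITRARY LINEAR SYSTEMS}\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent Summary

\noindent{\em Alexander and Hirschowitz showed that general points of bounded
multiplicity impose the expected number of conditions on the space of all forms
of large degree $d$ on $\PP^n$. We prove that the same holds for every subspace
of dimension at least $Cd^{n-1}$, where $C$ depends only on $n$ and on the bound
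for the multiplicities (theorem A). The exponent $n-1$ is optimal, and the result
holds on every complex projective variety. It comes from a criterion for
arbitrary linear systems (theorem B): if the system separates enough jets at one
point, unexpected sections can only be caused by a large subsystem satisfying a
differential equation. For double points we obtain an exact statement (theorem
C): every secant defect of such a variety comes from a cone over a variety of
smaller dimension.}

\section{Introduction}

We work over $\C$. Fix $n,m\geq2$, and put $\ell_\mu=\binom{n+\mu-1}{n}$ and
$\ell=\ell_m$.

\medskip
\noindent{\bf Theorem A.} {\em Let $V$ be any vector space of forms of degree $d$
on $\PP^n$ such that
$$\dim V\ \geq\ 20\,m^2\ell^4\binom{d+n-1}{n-1}.$$
Let $x_1,\dots,x_r$ be any number of general points, and let $m_1,\dots,m_r\leq m$.
Then the elements of $V$ having multiplicity at least $m_i$ at each $x_i$ form a
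space of the expected dimension $\max(0,\dim V-\sum\ell_{m_i})$.

The same holds for $V\subset H^0(X,L)$, where $L$ is any line bundle on a
projective variety $X$ of dimension $n$, $H$ is very ample, and $d=L\cdot H^{n-1}$.}

\medskip
Nothing is assumed about $V$ except its dimension. It may be cut out by base
conditions in special position, or be spanned by an arbitrary set of monomials.

Theorem A follows from a criterion in which the degree does not appear. In
classical language, a linear system {\em satisfies a Laplace equation of order
$\leq k$} if it does not separate $k$-jets at a general point. For a subspace
$W\subset V$, let $\rho_\mu(W)$ be the number of conditions imposed on $W$ by one
general point of multiplicity $\mu$. Our $r$ points impose at most
$$\lambda(W)=\codim_VW+\sum_i\rho_{m_i}(W)$$
conditions on $V$. So the expected number, $\min(\dim V,\sum\ell_{m_i})$, can be
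reached only if it is at most $\lambda(W)$ for every $W$. Up to an additive
constant, this necessary condition is sufficient.

\medskip
\noindent{\bf Theorem B.} {\em Let $V$ be a linear system on a variety of dimension
$n$ which separates jets of order $10m^6$ at a general point, and let
$m_1,\dots,m_r\leq m$. Suppose that
$$\lambda(W)\ \geq\ \min\Bigl(\dim V,\sum\ell_{m_i}\Bigr)+10m^2\ell^3$$
for every nonzero $W\subset V$ satisfying a Laplace equation of order $\leq m-1$.
Then general points of multiplicities $m_1,\dots,m_r$ impose the expected number of
conditions on $V$.}

\medskip
For double points the additive constant can be removed. Let $\sigma_r(X)$ denote the
closure of the union of the linear spans of $r$ points of $X$, and put
$\dim\emptyset=-1$.

\medskip
\noindent{\bf Theorem C.} {\em Let $X$ be a nondegenerate projective variety of
dimension $n$ whose hyperplane sections separate $3$-jets simultaneously at
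$40(n+1)^5$ general points. This is the case, whatever $n$ is, if they separate jets
of order $640$ at one point. Then there is a linear space $\Lambda$ (possibly the
whole space) such that the projection $X'$ of $X$ from $\Lambda$ has dimension less
than $n$, and for all $r\geq1$
$$\dim\sigma_r(X)=\min\{\,r(n+1)-1,\ \dim\Lambda+1+\dim\sigma_r(X')\,\}.$$
In particular every defective secant variety of $X$ is the cone over $\sigma_r(X')$
with vertex $\Lambda$.}

\medskip
Here is the plan of the proof. An arbitrary linear system has no useful trace or
residual on a divisor, so the Horace method of [AH], [AH1] is not available. We
start instead from a stationarity argument (3.1), which gives the expected number of
conditions up to a bounded error (3.2). The main point is to remove this error. We
show in 3.3 that $\mu+1$ points of multiplicity $\mu$ can be collided so that all of
the limiting conditions but one are fixed, while the last one moves freely in a
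pencil. After making many such collisions we look at two nearby problems. In the
first, most pencils contribute no condition and the others contribute two. In the
second, most of them contribute two. These problems have too few and too many
conditions respectively, by more than the error, so 3.2 solves both of them exactly.
Rado's theorem on independent transversals then solves the original problem (3.6).
This is carried out in \S4. In \S5 the same idea is applied modulo a subsystem,
which gives theorem C.

The closest earlier result is the asymptotic theorem of [AH2]. It treats the
complete systems $H^0(X,M\otimes L^k)$ with $L$ ample and $k$ large in terms of
$X,L,M,m$, and it allows positive characteristic. Over $\C$ and for $n\geq2$ it is a
special case of theorem A (see 6.1), and our proof does not use it. For double points,
sharp results are known for particular complete systems, such as Veronese varieties
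[AH], [AH1] and Segre--Veronese varieties with all degrees at least $3$ [ABGO].
Defective varieties have been classified in dimension two [T] and three [CC], and in
dimension four for secant lines [CCR]. Theorem C extends to all dimensions the
alternative found by Terracini for surfaces: a defective variety lies in a cone, or
else a projection from a centre of bounded dimension satisfies a Laplace equation of
order $\leq3$.

The stationarity argument is due to \AA dlandsvik [Ad]. It was found again by Nenashev
[N] and developed by Blomenhofer and Casarotti [BC], who deduce nondefectivity for
invariant varieties outside a short interval of values of $r$. Collisions of fat points
go back to Hirschowitz [H1] and were developed by Evain [E]. The limit of three double
points in a plane is described in [G], and collisions are applied to secant varieties in
[GO]. The free condition in 3.3 plays the part which the simple trace plays in the
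differential lemma of [AH].

Our constants are far from optimal. In particular we do not recover the bound $d\geq5$
of [AH], and we do not prove the conjecture of [H2] on plane curves, in which the
multiplicities may be comparable with the degree. The examples in 6.3 show which
features of the theorems cannot be improved.

\section{A reformulation of the theorems}

After shrinking the variety we may regard $V$ as a finite dimensional space of regular
functions on a smooth irreducible variety $X$ of dimension $n$. We put $N=\dim V$. In
this section we reduce the three theorems to propositions 2.2 and 2.3.

\begin{defn}
For $x\in X$, let $J^\mu_x$ be the space of differential functionals of order $<\mu$ at
$x$. It has dimension $\ell_\mu$. For $W\subset V$, the rank of $J_x^\mu\to W^*$ at a
general point is $\rho_\mu(W)$. We put $\rho(W)=\rho_m(W)$ and
$$\K_W(x)=\ker(J^m_x\to W^*).$$
We call $W$ {\em thin} if $W\neq0$ and $\rho(W)<\ell$.

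For a finite list $P=(m_1,\dots,m_r)$ of integers between $1$ and $m$, we put
$|P|=\sum\ell_{m_i}$, and write $W_P$ for the subspace of $W$ killed by
$J^{m_1}_{x_1},\dots,J^{m_r}_{x_r}$ for general points $x_i$. We say that $P$ has {\em
maximal rank} on $V$ if $\dim V_P=\max(0,N-|P|)$. When $P$ consists of $j$ double points
we write $W_j$ for $W_P$.
\end{defn}

\begin{prop}
Put $c=10m^2\ell^3$. Suppose that $V$ separates jets of order $m^2-1$ simultaneously at
$c$ general points, and that $\lambda(W)\geq\min(N,|P|)+c$ for every thin $W\subset V$.
Then $P$ has maximal rank on $V$.
\end{prop}

\begin{prop}
Let $m=2$, and suppose that $V$ separates $3$-jets simultaneously at $40(n+1)^5$ general
points. Let $r$ be the least integer such that $r$ general double points impose dependent
conditions on $V$. Then there is a subspace $B\subset V$, not depending on the points,
such that $\rho(B)\leq n$ and $V_r\subset B$.
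\end{prop}

We need two elementary lemmas.

\begin{lem}
If $V$ separates jets of order $10m^6$ at one point, then it satisfies the hypothesis on
jets in 2.2 and, when $m=2$, that in 2.3.
\end{lem}

\begin{proof}
Put $e=9m^4$. Choose $\binom{n+e}{n}$ points of $\C^n$ admitting Lagrange polynomials
$\phi_i$ of degree $\leq e$. The products of the $\phi_i^{m^2}$ with polynomials of degree
$<m^2$ separate jets of order $m^2-1$ at these points. They have degree at most $10m^6$, so
they are Taylor polynomials of elements of $V$. Rescaling the coordinates shows that $V$
separates the same jets at $\binom{n+e}{n}$ suitable points, hence at general ones. Now
$$\binom{n+e}{n}\,\ell^{-3}=\prod_{i=1}^n\frac{1+e/i}{(1+(m-1)/i)^3}.$$
Every factor is at least $1$, and the first two are at least $9m$ and $9m/2$. So
$\binom{n+e}{n}\geq10m^2\ell^3$. For $m=2$ we also have $\binom{n+144}{n}\geq40(n+1)^5$: this
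holds for $n=2$, and the ratio of the two sides increases with $n$.
\end{proof}

\begin{lem}
Suppose that the nonzero elements of $W$ have multiplicity at most $d$ at every point of
$X$, and that $W$ satisfies a Laplace equation of order $\leq k$. Then
$\dim W\leq k\binom{d+n-1}{n-1}$.
\end{lem}

\begin{proof}
On some open set, $W$ is killed by a nonzero linear differential operator of order
$k'\leq k$. Take a point where its symbol does not vanish. The initial forms of the elements
of $W$ at this point span a graded space of dimension $\dim W$, lying in degrees $\leq d$ and
killed by the symbol. The symbol maps the forms of degree $j$ onto those of degree $j-k'$. So
its kernel in degrees $\leq d$ has the same dimension as the space of polynomials whose terms
have degrees $d-k'+1,\dots,d$.
\end{proof}

\begin{proof}[Proof of theorem B]
Combine 2.2 and 2.4.
\end{proof}

\begin{proof}[Proof of theorem A]
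The divisor of a nonzero element of $V$ has degree $d$, hence multiplicity at most $d$ at
every smooth point. Put $\beta=\binom{d+n-1}{n-1}$. As $N>10m^6\beta$, lemma 2.5 shows that
$V$ separates jets of order $10m^6$ at a general point. By the same lemma a thin subspace $W$
has dimension at most $m\beta$, and so
$$\lambda(W)\geq N-m\beta+r.$$
If $|P|\leq N-m\beta-c$, this gives $\lambda(W)\geq|P|+c$. Otherwise, since
$N\geq(\ell+1)(m\beta+c)$, we have $r\geq|P|/\ell\geq m\beta+c$, and $\lambda(W)\geq N+c$.
Thus theorem B applies.
\end{proof}

\begin{proof}[Proof of theorem C]
The assertion about jets of order $640$ is 2.4. Let $V$ be the space of linear forms, let $r$
and $B$ be as in 2.3, and let $\Lambda$ be the linear space defined by $B$. Then
$\dim X'=\rho(B)-1<n$. For every $j$ we have
$$\codim_VV_j\leq\min\{\,j(n+1),\ \codim_VB+\codim_BB_j\,\}.$$
The first bound is attained for $j<r$. The second is attained for $j\geq r$, because then
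$V_j=B_j$. By Terracini's lemma, $\codim_VV_j=\dim\sigma_j(X)+1$ and
$\codim_BB_j=\dim\sigma_j(X')+1$. This gives the formula. The last assertion follows, since
$\sigma_j(X)$ is always contained in the cone over $\sigma_j(X')$.
\end{proof}

\section{Preliminaries}

\subsection*{Stabilising}

The first lemma is the stationarity argument of [Ad], [N], [BC], adapted to mixed
multiplicities.

\begin{lem}
Let $P'$ be obtained from $P$ by adding at least one point of each multiplicity occurring in
$P$. If $\rho(V_{P'})=\rho(V_P)$, there is a subspace $W\subset V$, not depending on the
points, such that $V_P\subset W$ and $\K_{V_P}=\K_W$ for general positions of the points.
Moreover
$$\codim_VV_P=\codim_VW+\sum_{\mu\in P}\rho_\mu(W).$$
\end{lem}

\begin{proof}
For general $x$, the space $\K_{V_P}(x)$ can only grow when a point is added to $P$. By
hypothesis it does not change when we add a general point of a multiplicity occurring in $P$.
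By symmetry, it does not change if we then remove one of the old points of that multiplicity.
So it does not depend on any of the points of $P$. Call it $\K(x)$, and let $W$ be the subspace
killed by $\K(x)$ for general $x$. Then $V_P\subset W$, whence $\K_W=\K$ and $W_P=V_P$.

Every subspace between $V_P$ and $W$ has the same kernel $\K$, hence the same ranks $\rho_\mu$.
So when the points of $P$ are imposed on $W$ one at a time, a point of multiplicity $\mu$
imposes exactly $\rho_\mu(W)$ conditions.
\end{proof}

\begin{lem}
Put $w=m\ell^2$, $h=\codim_VV_P$, $s=\dim V_P$ and $\delta=|P|-h$. Suppose that
$\lambda(W)>h+w$ for every thin $W\subset V$. If $s$ and $\delta$ are both positive, then both
are at most $w$.
\end{lem}

\begin{proof}
Enlarge $P$ in rounds, each adding one point of each multiplicity $1,\dots,m$. The rank $\rho$
of the remaining system cannot drop more than $\ell$ times. So after at most $\ell$ rounds we
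reach a list $Q$ to which 3.1 applies. The resulting subspace $W$ satisfies
$\lambda(W)\leq\codim V_Q\leq h+w$, so it is not thin. If $\rho(W)=\ell$, the points of $Q$
impose independent conditions, contrary to $\delta>0$. Hence $W=0$. Then $V_Q=0$, and
$s\leq w$.

Next shorten $P$ in rounds, each removing one point of each multiplicity still present. As
$s>0$, the rank stays between $1$ and $\ell$. So after at most $\ell$ rounds we reach a list
$Q$ to which 3.1 applies. Now $W\neq0$ and $\lambda(W)\leq\codim V_Q+w\leq h+w$. Hence
$\rho(W)=\ell$. The points of $Q$ impose independent conditions, and $\delta\leq w$.
\end{proof}

\subsection*{Colliding}

A {\em pencil} at a point $o$ is a pair $Z^-\subset Z^+$ of finite dimensional spaces of
differential functionals at $o$, with $\dim Z^+/Z^-=2$. Its {\em members} are the subspaces
lying strictly between $Z^-$ and $Z^+$.

Consider a family of systems of $g$ linear conditions, supported at variable points near $o$.
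We say that it {\em degenerates to} the pencil if the members have dimension $g$ and the
following holds for every finite dimensional space $F$ of holomorphic functions near $o$ and
every $s$:
\begin{quote}
if each system of the family kills a subspace of $F$ of dimension at least $s$, then so does
each member of the pencil.
\end{quote}

\begin{lem}
For $1\leq\mu\leq m$, the conditions imposed by $\mu+1$ points of multiplicity $\mu$ degenerate
to a pencil of functionals of order at most $m^2-1$.
\end{lem}

\begin{proof}
Take coordinates $(u,v,y)$ centred at $o$, where $y=(y_3,\dots,y_n)$. Write
$f=\sum y^\gamma f_\gamma(u,v)$, and put $\nu=\mu-|\gamma|$. Only the indices $\gamma$ with
$\nu\geq1$ matter.

Let $\mu$ of the points tend to $o$ along the $v$-axis. By Hermite interpolation in the
variable $v$, their conditions tend to the $\mu\ell_\mu$ conditions
\begin{equation}
f_\gamma\in(u,v^\mu)^\nu\qquad(|\gamma|<\mu).
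\end{equation}
These express the vanishing of certain Taylor coefficients of order less than $\mu^2$. Let
$\Pi_\nu$ be the space of polynomials of degree at most $2\nu-1$ in the ideal $(u,v^\mu)^\nu$.
Writing $S_{<\nu}$ for the polynomials in $u,v$ of degree less than $\nu$, we have
$$\Pi_\nu=u^\nu S_{<\nu}\quad(\nu<\mu),\qquad
\Pi_\mu=u^\mu S_{<\mu}\oplus\C\,u^{\mu-1}v^\mu .$$
Fix $a\in\C$, and take jets of order $\nu-1$ at the point $(1,a)$. This map is bijective on
$\Pi_\nu$ for $\nu<\mu$. On $\Pi_\mu$ its kernel is spanned by
$$\xi_a=u^{\mu-1}(v-au)^\mu .$$

Place the last point at $(\varepsilon,a\varepsilon,0)$. Suppose that $f^\varepsilon\in F$
satisfies (1), has multiplicity at least $\mu$ at this point, and tends to $f$ as
$\varepsilon\to0$. The function $f^\varepsilon_\gamma(\varepsilon u,\varepsilon v)$ has
multiplicity at least $\nu$ at $(1,a)$. Its part of degree $\leq2\nu-1$ lies in $\Pi_\nu$, and
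the rest is $O(\varepsilon^{2\nu})$. So this part is itself $O(\varepsilon^{2\nu})$, modulo
$\C\xi_a$ when $\nu=\mu$. Its terms of degree $j$ carry the factor $\varepsilon^j$ with
$j<2\nu$. Dividing by this factor and passing to the limit gives
\begin{equation}
\text{the part of $f_\gamma$ of degree $\leq2\nu-1$ is }
\begin{cases}\text{zero}&\text{if }\gamma\neq0,\\
\text{in }\C\xi&\text{if }\gamma=0,\end{cases}
\end{equation}
with $\xi=\xi_a$. By compactness of the Grassmannian, conditions (1) and (2) therefore define
a subspace of $F$ of dimension at least $s$, for every $a$.

The $\xi_a$ span the space $\Xi$ of products of $u^{\mu-1}$ with binary forms of degree $\mu$.
Let $F'\subset F$ be defined by (1) and (2) with $\C\xi$ replaced by $\Xi$, and let
$\pi:F'\to\Xi$ be the obvious map. The dimension of $\pi^{-1}(\C\xi)$ is $\dim\ker\pi+1$ if $\xi$
is in the image of $\pi$, and $\dim\ker\pi$ if not. As it is at least $s$ for a spanning set of
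$\xi$, it is at least $s$ for every nonzero $\xi\in\Xi$. Letting $\xi$ vary in the span of
$u^{\mu-1}v^\mu$ and $u^\mu v^{\mu-1}$ gives the pencil. Each member consists of
$(\mu+1)\ell_\mu$ conditions, of order at most $\max(\mu^2-1,2\mu-1)\leq m^2-1$.
\end{proof}

The following variant is used only in \S5.

\begin{lem}
Let $y_1,\dots,y_\nu$ be some of the coordinates at $o$, and let $\Phi$ be the slice through $o$
on which the other coordinates are constant. Consider the conditions
$\partial_1f=\dots=\partial_\nu f=0$ at one point of $\Phi$ if $\nu=1$, and at three points of
$\Phi$ if $\nu\geq2$. They degenerate to a pencil of functionals of order at most $3$, all of
which kill the functions independent of $y_1,\dots,y_\nu$.
\end{lem}

\begin{proof}
If $\nu=1$, take $Z^-=0$ and $Z^+=\langle\partial_1,\partial_1^2\rangle$. The functionals which
kill a subspace of $F$ of dimension at least $s$ form a linear space. If this space contains
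$\partial_1$ at all points of $\Phi$, it contains $Z^+$.

If $\nu\geq2$, take the points $o$, $o+\varepsilon e_1$ and $o+a\varepsilon e_2$, with $a\neq0$.
Difference quotients give, in the limit, the space $Z^-$ of dimension $3\nu-1$ spanned by the
$\partial_i$, $\partial_1\partial_i$ and $\partial_2\partial_i$. Two of these quotients tend to
$\partial_1\partial_2$. Their difference, divided by $\varepsilon/2$, tends to
$\partial_1^2\partial_2-a\,\partial_1\partial_2^2$. So we take
$Z^+=Z^-+\langle\partial_1^2\partial_2,\partial_1\partial_2^2\rangle$. The two members not yet
obtained are limits of the others.
\end{proof}

\subsection*{Choosing}

We use Rado's theorem [R] in its usual defect form.

\begin{prop}[Rado]
Let $L_1,\dots,L_p$ be finite dimensional subspaces of a complex vector space. Then general
vectors $\xi_k\in L_k$ span a space of dimension
$$\min_{I\subset\{1,\dots,p\}}\Bigl(\dim\sum_{k\in I}L_k+p-|I|\Bigr).$$
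\end{prop}

Given pencils $Z_k^-\subset Z_k^+$ for $1\leq k\leq p$, and a set $I$ of indices, put
$$Z_I=\bigoplus_{k\in I}Z_k^+\ \oplus\ \bigoplus_{k\notin I}Z^-_k .$$
Its dimension exceeds that of a direct sum of members by $2|I|-p$.

\begin{lem}
Let $p=3q$, and let the $Z_k^+$ act as functionals on a finite dimensional space $F$. Suppose that
$Z_I\to F^*$ is injective whenever $|I|=q$, and surjective whenever $|I|=2q$. Then for general
members $Z_k$, the map $\bigoplus Z_k\to F^*$ has maximal rank.
\end{lem}

\begin{proof}
The space $Z_\emptyset$ injects into $F^*$. Let $E$ be the quotient and $L_k$ the image of $Z_k^+$
in $E$. The dimension of $\sum_{k\in I}L_k$ is $2|I|$ if $|I|\leq q$, at least $2q$ if
$q\leq|I|\leq2q$, and $\dim E$ if $|I|\geq2q$. It is thus always at least $\min(|I|,\dim E)$. By
3.5, general vectors of the $L_k$ span a space of dimension $\min(p,\dim E)$.
\end{proof}

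\section{Proof of 2.2}

Put $s=\dim V_P$ and $\delta=|P|-\codim V_P$, so that $s-\delta=N-|P|$. Suppose that $s$ and
$\delta$ are both positive. Since $c>w=m\ell^2$, lemma 3.2 applies and gives
\begin{equation}
|s-\delta|<w .
\end{equation}

Put $q=2w$ and $p=3q$. As $\delta>0$, the hypothesis on jets shows that $P$ has more than $c$
points. So some multiplicity $\mu$ occurs more than $c/m\geq p(m+1)$ times. Set aside $p$ groups of
$\mu+1$ points of this multiplicity, and let $P'$ be the list of the remaining points. Choose
general points $o_1,\dots,o_p$, and let $Z_k^-\subset Z_k^+$ be the pencil of 3.3 at $o_k$. By the
hypothesis on jets, $\bigoplus Z_k^+$ injects into $V^*$. Now choose the points of $P'$ in general
position, and put $F=V_{P'}$.

By semicontinuity, the points of $P$ leave a space of dimension at least $s$ wherever they are
placed. Applying 3.3 to the $p$ groups in turn, we find that
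\begin{equation}
\text{any members $Z_1,\dots,Z_p$ kill a subspace of $F$ of dimension at least $s$.}
\end{equation}

Fix $I$, and let $V'\subset V$ be the subspace killed by $Z_I$. Let $h',s',\delta',\lambda'$ be the
quantities of 3.2 for the system $V'$ and the list $P'$. For thin $W\subset V'$ we have, using (3),
$$\lambda'(W)\geq\lambda(W)-\dim Z_I-p(m+1)\ell\geq N-w+c-\dim Z_I-p(m+1)\ell .$$
Also $h'\leq N-\dim Z_I$ and $p(m+1)\ell\leq9m^2\ell^3$. Hence
$$\lambda'(W)-h'\geq m^2\ell^3-w>w,$$
and 3.2 applies to $V'$ and $P'$. Counting conditions gives
$$s'-\delta'=(s-\delta)+p-2|I| .$$

If $|I|=q$, this exceeds $w$ by (3), so 3.2 forces $\delta'=0$. Thus $P'$ and $Z_I$ together impose
independent conditions on $V$. In other words $\dim F=N-|P'|$, and $Z_I\to F^*$ is injective.

If $|I|=2q$, it is less than $-w$, so 3.2 forces $s'=0$. Thus $Z_I\to F^*$ is surjective.

By 3.6, general members of the pencils kill a subspace of $F$ of dimension
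$\max(0,N-|P|)=\max(0,s-\delta)$. This is less than $s$, contradicting (4).\qed

\section{Double points}

In this section we prove 2.3. Thus $m=2$. We put $D=n+1$, $T_x=J_x^2$ and $w=\binom D2$. For any
system $W$ we have $\rho(W_j)=\dim W_j-\dim W_{j+1}$. The hypothesis on jets gives $r>40D^5$.

We first construct $B$ and prove the analogue of 3.2 modulo $B$. The new difficulty is that the
points may impose dependent conditions on $B$ itself. Lemma 5.3 moves these dependences away from
the points which we want to collide.

\subsection*{The base}

For $W\subset V$ put
$$e(W)=\codim_VW-r\,(D-\rho(W)).$$
As $r-1$ general double points impose independent conditions, we have
$(r-1)D\leq\codim W+(r-1)\rho(W)$, and so $e(W)\geq-D$. Call $W$ {\em critical} if $\rho(W)<D$ and
$e(W)\leq38D^4$. Let $B$ be the sum of all critical subspaces.

\begin{lem}
We have $\rho(B)<D$.
\end{lem}

\begin{proof}
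For any two subspaces $S$ and $W$,
\begin{equation}
e(S+W)+e(S\cap W)=e(S)+e(W)-rg,
\end{equation}
where $g=\rho(S)+\rho(W)-\rho(S+W)-\rho(S\cap W)\geq0$. Suppose that $\rho(B)=D$. Add critical
subspaces one at a time, each raising the rank, until the rank is $D$. There are at most $D$ steps,
and by (5) each step raises $e$ by at most $38D^4+D-rg$. Write the final sum as $S+W$, where $W$ is
the last summand. Then $S$ and $W$ have rank less than $D$, and
$$0\leq\codim(S+W)=e(S+W)\leq39D^5-rg .$$
Hence $g=0$.

We can therefore choose $f_1,\dots,f_D$, with independent $1$-jets at a general point $x$, in three
groups. The first lies in $S\cap W$. The first two together lie in $S$ and span its $1$-jets. The
first and third lie in $W$ and span its $1$-jets. Take $f_i$ in the second group and $f_j$ in the
third; neither group is empty. The functions $t_k=\tau f_k$ are local coordinates near $(1,x)$ on
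$\C^*\times X$, where $\tau$ is the coordinate on $\C^*$. The function $\tau f$ is independent of
$t_j$ if $f\in S$, and of $t_i$ if $f\in W$. So
$$f\longmapsto\frac{\partial^2(\tau f)}{\partial t_i\,\partial t_j}(1,x)$$
is a functional of order at most $2$ which kills $S+W$. It is nonzero, as one sees by applying it
to $f_j^2/f_i$. Taken at $40D^5$ general points, these functionals are independent on $V$. So
$\codim(S+W)\geq40D^5$, a contradiction.
\end{proof}

\begin{lem}
Let $V'\subset V$ have codimension at most $37D^4$, and let $j\leq r$. Let $s'$ be the dimension of
the image of $V'_j$ in $V/B$, and put $\delta'=jD-\codim_{V'}V'_j$. If $s'$ and $\delta'$ are both
positive, then both are at most $w$.
\end{lem}

\begin{proof}
Put $a_h=\rho(V'_h)$. Suppose that $a_h=a_{h+1}<D$ for some $h\leq r+D$. The subspace $W\subset V'$
given by 3.1 has codimension at most $h(D-a_h)$ in $V'$. So $e(W)\leq37D^4+D^2$ and $W$ is
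critical, whence $V'_h\subset B$.

As $s'>0$, this does not occur for $h\leq j$. So the values $a_h<D$ with $h\leq j$ are distinct and
nonzero, and $\delta'=\sum_{h<j}(D-a_h)\leq w$.

As $\delta'>0$, we have $a_j<D$. The first $h\geq j$ with $a_h=a_{h+1}$ is less than $j+D$, so
$V'_h\subset B$. Hence $s'\leq a_j+\dots+a_{h-1}\leq w$.
\end{proof}

\subsection*{Anchoring}

Suppose from now on that the image of $V_r$ in $V/B$ has dimension $s>0$, and put
$\delta=rD-\codim V_r>0$. We shall reach a contradiction. By 5.2 we have $|s-\delta|<w$.

Number the points $x_0,\dots,x_{r-1}$, so that $B_h$ is defined by the points $x_i$ with $i<h$. Put
$b_h=\rho(B_h)$ and $\beta_h=\dim B_h$ for general points. Let $q=2D^2$ and $p=3q$. Divide the last
$3pD=18D^3$ indices into $D$ blocks of $3p$ consecutive indices. The sequence $b_h$ is
nonincreasing and lies between $0$ and $n$. So it is constant on some block, with value $b$ say.
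Let $h_0$ be the first index of this block. Lemma 3.1, applied to $B$, gives a fixed subspace
$A\subset B$ with $\rho(A)=b$ and $B_{h_0}\subset A$ for general points.

Put $h_1=h_0+p$ if $b=n$, and $h_1=h_0+3p$ otherwise. Call $x_i$ {\em early} if $i<h_0$, {\em middle}
if $h_0\leq i<h_1$, and {\em late} if $i\geq h_1$. There are at most $18D^3\leq h_0$ late points. The
{\em anchor} of a late point $x_i$ is the early point $x_{i-h_1}$.

A late index $i$ is {\em stationary} if $b_i=b_{i+1}$. In that case 3.1 gives a fixed subspace $A_i$
with $\K_{B_i}=\K_{A_i}$ for general points. For the other late indices the numbers $b_i$ are
distinct and lie between $1$ and $n$. So, summing over those indices,
\begin{equation}
\sum b_i\leq w,\qquad\sum(D-b_i)\leq w .
\end{equation}

All points will be taken in a small polydisc $U$ on which $A$, $B$ and the $A_i$ have constant rank.
Dividing $V$ by a unit, we may assume that $1\in A$ if $A\neq0$, and that $1\in B$ if $B\neq0$. By
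the constant rank theorem we can choose the coordinates so that the elements of $A$ depend only on
the first $b-1$ of them, and the elements of $B$ only on the first $\rho(B)-1$. The slices on which
these coordinates are constant are the {\em $A$-leaves} and the {\em $B$-leaves}. For the zero
subspace, the only leaf is $U$. The leaves have positive dimension by 5.1. We record two facts.
\begin{itemize}
\item An element of $A$ (resp.\ $B$) which is singular at a point is singular along the whole
$A$-leaf (resp.\ $B$-leaf) through that point.
\item If $A\neq0$, then $\K_A(x)$ is spanned by the $D-b$ partial derivatives along the $A$-leaf. If
$A=0$, then $\K_A(x)=T_x$.
\end{itemize}

\begin{lem}
Choose the early and late points in $U$, each late point lying on the $B$-leaf of its anchor. Choose
an $A$-leaf for each middle point. Then there are subspaces $K_i\subset T_{x_i}$ of dimension $D-b_i$
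for the late indices, equal to $\K_{A_i}(x_i)$ when $i$ is stationary, with the following property.
Wherever the middle points lie on their leaves, the conditions
$$T_{x_i}\ \text{(early)},\qquad\K_A(x_i)\ \text{(middle)},\qquad K_i\ \text{(late)}$$
define a subspace of $V$ of dimension at least $s+\beta_{h_0}$.
\end{lem}

\begin{proof}
Let $\mathbf y$ denote the coordinates of the middle points along their $A$-leaves, and $\mathbf z$
all the other coordinates of the $r$ points. For middle indices put $K_i=\K_A(x_i)$. We prove the
following statement by descending induction on $h$, for $h_0\leq h\leq r$. The case $h=h_0$ is the
lemma.
\begin{quote}
$(*_h)$ For every $\mathbf z$ such that each late point $x_i$ with $i\geq h$ lies on the $B$-leaf of
its anchor, there are subspaces $K_i$ as in the statement for the late $i\geq h$, such that for every
$\mathbf y$ the conditions $T_{x_i}$ $(i<h)$ and $K_i$ $(i\geq h)$ define a subspace $G_h$ of
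dimension at least $s+\beta_h$.
\end{quote}
The set of $\mathbf z$ for which such $K_i$ exist is closed, because the $K_i$ vary in Grassmannians
and the inequality is a closed condition for each $\mathbf y$. The statement $(*_r)$ follows by
semicontinuity from $\dim V_r=s+\beta_r$.

Assume $(*_{h+1})$. Take $\mathbf z$ as in $(*_{h+1})$, with $x_0,\dots,x_h$ general. As
$B_{h_0}\subset A$, the spaces $B_h$ and $B_{h+1}$ do not depend on $\mathbf y$. Put
$K_h=\K_{B_h}(x_h)$. For a middle index this is $\K_A(x_h)$. For a late index it does not depend on
$\mathbf y$, and it has the required form.

Every $K_i$ with $i\geq h$ kills $B_h$. For $i=h$ this is the definition. For a middle index it holds
because $B_h\subset A$. For a late index $i>h$ it holds because the elements of $B_h$ are singular at
the anchor, hence at $x_i$. So $B_h\subset G_h$, and $T_{x_h}$ has rank exactly $b_h$ on $G_h$.
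Therefore
$$\dim G_h=\dim G_{h+1}+b_h\geq s+\beta_{h+1}+b_h=s+\beta_h .$$
By closedness, the conclusion of $(*_h)$ holds for all $\mathbf z$ allowed in $(*_{h+1})$, and these
include all those allowed in $(*_h)$.
\end{proof}

\subsection*{End of the proof of 2.3}

Choose the anchors, and $p$ further points $o_1,\dots,o_p$, in general position in $U$. Divide the
middle points into $p$ equal groups, and assign to the $k$-th group the $A$-leaf through $o_k$. The
conditions $\K_A(x_i)$ of this group degenerate to a pencil $Z_k^-\subset Z_k^+$ of order at most $3$
which kills $A$. This is 3.4 if $A\neq0$, and 3.3 with $\mu=2$ if $A=0$.

Place each late point close to its anchor, and distinct from it, on a coordinate line in the
$B$-leaf. When two double points collide along a line, their conditions tend to $2D$ independent
functionals of order at most $3$, namely (1) with $\mu=2$. So by the hypothesis on jets we may
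assume that the $Z_k^+$ and the spaces $T_x$ at the anchors and late points are independent on $V$.

Finally choose the remaining early points, $j$ in number, in general position, and take the $K_i$
given by 5.3. Let $G$ be the subspace killed by the early $T_{x_i}$ and the late $K_i$. It contains
$B_{h_0}$, which the pencils kill. Put $F=G/B_{h_0}$. By 5.3 and the definition of degeneration,
\begin{equation}
\text{any members $Z_1,\dots,Z_p$ kill a subspace of $F$ of dimension at least $s$.}
\end{equation}
We have $\beta_{h_0}=\beta_r+\sum_{h_0\leq i<r}b_i$ and $s+\beta_r=N-rD+\delta$. So the expected
dimension of this subspace is
\begin{equation}
N-\beta_{h_0}-h_0D-\sum_{h_0\leq i<r}(D-b_i)=s-\delta .
\end{equation}

We check the hypotheses of 3.6. For $|I|=q$ or $2q$, let $V'$ be the subspace killed by $Z_I$, by
$T_x$ at the anchors, by the stationary $K_i$, and, only when $|I|=q$, by the whole of $T_{x_i}$ at
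the other late points. This subspace does not depend on the $j$ remaining early points. Its
codimension is at most $2\cdot18D^3\cdot D+p\leq37D^4$, so 5.2 applies. Moreover
$V'_j\cap B=B_{h_0}$. Hence $s'-\delta'$ equals $N-\beta_{h_0}$ minus the total number of conditions.
Note that $q-2w>w$.

If $|I|=q$, then (6) and (8) give $s'-\delta'\geq s-\delta+q-w>w$, so $\delta'=0$. In particular the
conditions defining $G$, together with $Z_I$, are independent on $V$. Thus $G$ has the expected
dimension, and $Z_I\to F^*$ is injective.

If $|I|=2q$, then $s'-\delta'\leq s-\delta-q+w<-w$, so $s'=0$. Thus $V'_j=B_{h_0}$, and $Z_I\to F^*$
is surjective.

By 3.6 and (8), general members kill a subspace of $F$ of dimension $\max(0,s-\delta)<s$. This
contradicts (7). Hence $V_r\subset B$, and 2.3 follows from 5.1.\qed

\section{Consequences and examples}

\begin{cor}
Let $X$ be a projective variety of dimension $n\geq2$, and let $L,M$ be line bundles on $X$. Let
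$V^{(k)}\subset H^0(X,M\otimes L^k)$ be any subspaces with $\dim V^{(k)}/k^{n-1}\to\infty$. Then for
$k$ large, every generic union of points of multiplicities at most $m$ has maximal rank on $V^{(k)}$.
This applies in particular to the complete systems whenever $L$ is big.
\end{cor}

\begin{proof}
The degree $d$ in theorem A is $O(k)$.
\end{proof}

For instance, take $V=H^0(\PP^2,\mathcal I_Z(d))$, where $Z$ is any subscheme, such as a union of fat
points of arbitrary multiplicities in special position. If $\dim V\geq20m^2\ell^4(d+1)$, then further
general points of multiplicities at most $m$ impose the expected number of conditions on $V$, however
many of them there are.

\begin{cor}
Let $X$ satisfy the hypothesis of theorem C, and suppose that it is preserved by a linear group acting
irreducibly. Then all secant varieties of $X$ have the expected dimension.
\end{cor}

\begin{proof}
With $r$ and $B$ as in 2.3, consider the span of the spaces $V_r$ as the $r$ general points vary. It is
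invariant and contained in $B\neq V$. So it is zero.
\end{proof}

\begin{exs}\
\begin{enumerate}
\item The order of growth $d^{n-1}$ in theorem A is optimal. The forms of degree $d\geq2$ in
$x_0,\dots,x_{n-1}$ make up a system on $\PP^n$ of dimension $\binom{d+n-1}{n-1}$. A double point
imposes only $n$ conditions on it.

\item Theorem A is false in characteristic $p>0$. The $p$-th powers of the forms of degree $d/p$ make up
a system whose dimension has order $d^n$, and a double point imposes only one condition on it.

\item Cones do occur in theorem C. Take any system of polynomials on $\C^n$ satisfying its hypothesis,
and add all polynomials in one of the variables up to a very large degree. A double point imposes at
most two conditions on the added subspace, so the resulting variety is defective.

\item In theorem C, $3$-jets cannot be replaced by $2$-jets, at any number of points. Embed
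$\PP^1\times\PP^{n-1}$ by $\mathcal O(2k,2)$. For $k$ large, this system separates $2$-jets at as many
general points as we like. Put $r=(k+1)n-1$. Then $N=(2k+1)\binom{n+1}2\leq r(n+1)$, and yet the square
of a section of $\mathcal O(k,1)$ through $r$ general points is singular at all of them. So the variety
is defective, although its automorphism group acts irreducibly, and the conclusion of 6.2 fails.

\item For the same reason, the exceptional quartics recalled in [AH] show that the order $640$ in theorem
C cannot be lowered to $4$. We do not know whether $5$ suffices. Nor do we know whether the additive
constant in theorem B can be removed for $m\geq3$, as it is for double points in theorem C.
\end{enumerate}
\end{exs}

\noindent{\bf References}

\begin{list}{}{\setlength{\leftmargin}{2cm}\setlength{\labelwidth}{1.8cm}\setlength{\itemsep}{0pt}}
\item[{[ABGO]}] H. Abo, M. C. Brambilla, F. Galuppi, A. Oneto: {\em Non-defectivity of Segre--Veronese
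varieties.} Proc. Amer. Math. Soc. Ser. B 11 (2024) 589--602.
\item[{[Ad]}] B. \AA dlandsvik: {\em Varieties with an extremal number of degenerate higher secant
varieties.} J. reine angew. Math. 392 (1988) 16--26.
\item[{[AH]}] J. Alexander, A. Hirschowitz: {\em Generic hypersurface singularities.} Proc. Indian Acad.
Sci. Math. Sci. 107 (1997) 139--154.
\item[{[AH1]}] J. Alexander, A. Hirschowitz: {\em Polynomial interpolation in several variables.} J.
Algebraic Geom. 4 (1995) 201--222.
\item[{[AH2]}] J. Alexander, A. Hirschowitz: {\em An asymptotic vanishing theorem for generic unions of
multiple points.} Invent. Math. 140 (2000) 303--325.
\item[{[BC]}] A. Taveira Blomenhofer, A. Casarotti: {\em Nondefectivity of invariant secant varieties.}
arXiv:2312.12335.
\item[{[CC]}] L. Chiantini, C. Ciliberto: {\em On the classification of defective threefolds.}
arXiv:math/0312518.
\item[{[CCR]}] L. Chiantini, C. Ciliberto, F. Russo: {\em On secant defective varieties, in particular of
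dimension 4.} arXiv:2011.01105.
\item[{[E]}] L. Evain: {\em Computing limit linear series with infinitesimal methods.} Ann. Inst. Fourier
57 (2007) 1947--1974.
\item[{[G]}] F. Galuppi: {\em Collisions of fat points and applications to interpolation theory.}
arXiv:1803.02746.
\item[{[GO]}] F. Galuppi, A. Oneto: {\em Secant non-defectivity via collisions of fat points.}
arXiv:2104.02522.
\item[{[H1]}] A. Hirschowitz: {\em La m\'ethode d'Horace pour l'interpolation \`a plusieurs variables.}
Manuscripta Math. 50 (1985) 337--388.
\item[{[H2]}] A. Hirschowitz: {\em Une conjecture pour la cohomologie des diviseurs sur les surfaces
rationnelles g\'en\'eriques.} J. reine angew. Math. 397 (1989) 208--213.
\item[{[N]}] G. Nenashev: {\em A note on Fr\"oberg's conjecture for forms of equal degrees.} C. R. Math.
Acad. Sci. Paris 355 (2017) 272--276.
\item[{[R]}] R. Rado: {\em A theorem on independence relations.} Quart. J. Math. Oxford 13 (1942) 83--89.
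\item[{[T]}] A. Terracini: {\em Su due problemi concernenti la determinazione di alcune classi di
superficie, considerate da G. Scorza e da F. Palatini.} Atti Soc. Nat. Mat. Modena 6 (1921--22) 3--16.
\end{list}

\end{document}
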